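# The orbit method for branching laws with continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be an irreducible unitary representation of a real reductive group $G$, and $G'$ a reductive subgroup. Under a null cone condition on the wave front set, we prove that the branching law of $\pi|_{G'}$ is asymptotically the projection of the wave front cycle of $\pi$, multiplicities included. We assume neither temperedness nor discrete decomposability, and the spectrum may consist of degenerate series. When $G'$ acts freely with finite reduced spaces, the Corwin–Greenleaf multiplicity formula holds exactly for large generic parameters.

**Contents**

Introduction
§1. Semiclassical families and limit measures
§2. Generic geometry of the moment map
§3. The microsupport at infinity
§4. Decay along the continuous spectrum
§5. Asymptotic branching formula (general case)
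§6. Exact multiplicities (free case)
§7. Discrete spectra in the branching laws

## Introduction

Kobayashi and Ørsted [KO] studied the restriction of the minimal representation $\varpi^{p,q}$ of $O(p,q)$ to $O(p',q')\times O(p'',q'')$. They found the branching law when it is discrete, constructed discrete summands in the other cases, and made conjectures about the rest. Their results follow the projection of the minimal nilpotent orbit: elliptic orbits in the image go with discrete spectrum, and hyperbolic orbits with the conjectured continuous spectrum.

This is an instance of Kirillov's rule, which says that restricting a representation corresponds to projecting its coadjoint orbit. The rule is exact for nilpotent groups (Corwin–Greenleaf [CG]) and asymptotic for compact groups (Heckman [He]). We prove it asymptotically for real reductive groups.

Identify Lie algebras with their duals, and let $\mu:\mathfrak g\to\mathfrak g'$ be the projection. Let $\chi:\mathfrak g'\to\mathbb R^n$ be given by homogeneous generators of the invariant polynomials. An irreducible unitary representation $\pi$ need not come with an orbit, but it has a wave front cycle
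$$\omega=\sum_i m_i\,\beta_{\mathcal O_i},\qquad \dim\mathcal O_i=2d .$$
This is a combination of Liouville measures of nilpotent orbits, with support $W=\operatorname{WF}(\pi)$. Our hypothesis is

$$\text{if }\xi\in W\text{ and }\chi(\mu\xi)=0,\text{ then }0\in\overline{G'\xi}.\tag{F}$$

It holds for all admissible restrictions, for minimal representations and all symmetric pairs, for the oscillator representation and all dual pairs, and for every $\pi$ when the pair is $(U(p,q),U(p,q-1))$ or its orthogonal analogue (see §7.2).

Put $\Sigma=\chi(\mu W)$. In §2 we define an open dense set of *generic* points of $\Sigma$. Near such a point, $\Sigma$ lifts to an affine subspace of a Cartan subalgebra. Its hyperbolic directions form a space $\mathfrak a$ of dimension $r\ge0$, which acts properly, by Hamiltonian flows, on the corresponding part of $W$.

For $\tau\in\widehat{G'}$, write $i\lambda_\tau$ for the infinitesimal character. Let $\Theta^h_\tau(b)$ be the character of $\tau$ near the identity, tested against the Fourier transform of $b(h\,\cdot)$.

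**Theorem A** (the asymptotic branching law; see Theorem 5.1). *Assume (F), and let $U$ be a small neighbourhood of a generic point of $\Sigma$.*

*1) For small $h>0$, the part of $\pi|_{G'}$ with $\chi(h\lambda_\tau)\in U$ has the form*
$$\int_{\mathfrak a}^{\oplus}\ \bigoplus_{s(\tau)=s}m(\tau)\,\tau\ ds .$$
*The sums and the multiplicities are finite, and $s(\tau)$ is the $\mathfrak a$-component of $\lambda_\tau$.*

*2) For every $b\in C_c^\infty(\chi^{-1}U)$,*
$$\lim_{h\to0}\ h^d\int_{\mathfrak a}\sum_{s(\tau)=s}m(\tau)\,\Theta_\tau^h(b)\,\frac{ds}{(2\pi)^r}\;=\;\int_{W/\mathfrak a}b\circ\mu\ d\omega .$$

Like Heckman's theorem, this describes the multiplicities on average. The representations $\tau$ may be singular and non-tempered, as they are in [KO].

If $G$ is linear and $G'$ acts freely over $U$, then the $\tau$ that occur are tempered, and are attached to regular orbits $\mathcal O'$. Let $\overline m(\mathcal O')$ be the mean of $m(\tau)$ over the finitely many $\tau$ attached to $\mathcal O'$. There is only one such $\tau$ if the Cartan subgroup is connected, for example for discrete series.

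**Theorem B** (the Corwin–Greenleaf formula; see Theorem 6.1). *In this situation, suppose $2d=\dim G'+\operatorname{rank}G'$. Then for small $h$, almost every continuous parameter, and every admissible orbit $\mathcal O'$ with $\chi(h\mathcal O')\in U$,*
$$\overline m(\mathcal O')=\sum_i m_i\ \#\Big(\big(\mathcal O_i\cap\mu^{-1}(h\mathcal O')\big)/G'\Big).$$
*For larger $d$, the rescaled multiplicities converge weakly to the symplectic volumes of these quotients.*

**Theorem C** (discrete spectrum; see Theorem 7.1). *Assume (F). A generic point of $\Sigma$ lies in the asymptotic cone of the discrete spectrum of $\pi|_{G'}$ if and only if $\Sigma$ is elliptic near that point.*

We prove Theorems A and B for families $\pi_h$ as well. They therefore also cover Heckman's regime, in which the orbit of $\pi_h$ has size $1/h$.

For non-compact $G$, geometric multiplicity formulas have mainly been obtained for admissible restrictions. See Duflo–Heckman–Vergne [DHV] and Paradan [Pa] for discrete series, and Hochs–Song–Yu [HSY] for $K$-types of tempered representations. Kobayashi–Nasrin [KN] computed Corwin–Greenleaf numbers for certain holomorphic orbits. Wave front sets were related to the support of a restriction by Howe [Ho] and Harris–He–Ólafsson [HHO], and to its discreteness by Kitagawa [Ki]. Closest in method is the work of Nelson–Venkatesh [NV], whose operator calculus we use. They found the asymptotics of relative characters for tempered Gan–Gross–Prasad pairs, where multiplicity one is known beforehand.

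The main difficulty is that $\mu$ is not proper on $W$. Spectral mass could be lost at infinity, or return from there after a long time. After the preparations of §1 and §2, we exclude the first possibility in §3 by invariant theory. We exclude the second in §4, using the fact that $\mathfrak g$ shifts the continuous parameter in an imaginary direction. This phenomenon was emphasized by Neretin [Ne]. In §5 we compare two traces and obtain Theorem A. Theorems B and C are proved in §6 and §7.

## §1. Semiclassical families and limit measures

**1.1.** Let $G$ be a connected finite cover of the identity component of a self-adjoint real algebraic matrix group. We call $G$ *linear* if the cover is trivial. Let $\mathfrak g=\mathfrak k+\mathfrak p$ be the Cartan decomposition. Let $G'$ be the analytic subgroup of a self-adjoint algebraic subalgebra $\mathfrak g'$, and put $K'=K\cap G'$.

We identify duals by $\langle X,Y\rangle=\operatorname{tr}XY$. We also use the Euclidean product $(X,Y)=\operatorname{tr}X\,{}^tY$, and put $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. Jordan decompositions are written $\lambda=\lambda_s+\lambda_n$.

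For a unitary representation $(\pi,\mathcal H)$, put $\widehat X=-ih\,d\pi(X)$. Let $\Lambda^2-1$, $\Delta'$ and $\Delta_{K'}$ be the sums $\sum\widehat X_j^2$ over orthonormal bases of $\mathfrak g$, $\mathfrak g'$ and $\mathfrak k'$, respectively. The Sobolev space $\mathcal H^s$ has norm $\|v\|_s=\|\Lambda^sv\|$.

Let $Q=(Q_1,\dots,Q_n)$ be the elements of the centre of $U(\mathfrak g'_{\mathbb C})$ that act on $\tau$ by $\chi(h\lambda_\tau)$. Their closures are commuting self-adjoint operators. Define the polynomial $\Omega$ by $\Omega(\chi(\lambda))=\langle\lambda,\lambda\rangle$. Then
$$\Delta'=\Omega(Q)+2\Delta_{K'}+\text{const}\cdot h^2.\tag{1.1.1}$$

**1.2.** For $a(\xi)=\int\check a(X)e^{i\langle\xi,X\rangle}dX$, put
$$\operatorname{Op}(a)=\int\psi_0(hX)\,\check a(X)\,\pi(\exp hX)\,dX ,$$
where $\psi_0$ is an even cutoff of small support, equal to $1$ near $0$. Write $\operatorname{Op}'$ for the same construction on $G'$, and put $\Theta^h_\tau(b)=\operatorname{tr}_\tau\operatorname{Op}'(b)$.

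Let $S^m$ be the class of symbols with $\partial^\alpha a=O(\langle\xi\rangle^{m-|\alpha|})$. An operator *has order $m$* if it is bounded $\mathcal H^{s+m}\to\mathcal H^s$ for each $s$, uniformly in $h$ and $\pi$. It is *negligible* if it is $O(h^\infty)$ between any two Sobolev spaces.

**Fact 1.2** (see [NV]).
*1) For $a\in S^m$, the operator $\operatorname{Op}(a)$ has order $m$ and formal adjoint $\operatorname{Op}(\bar a)$. On polynomials, $\operatorname{Op}$ is symmetrization in the $\widehat X$. It is equivariant for $G$ and $\mathfrak g$ up to negligible operators.*

*2) For $a_j\in S^{m_j}$, we have $\operatorname{Op}(a_1)\operatorname{Op}(a_2)=\sum_{j<J}h^j\operatorname{Op}(a_1\star_ja_2)+h^JR_J$. Here $R_J$ has order $m_1+m_2-J$, the $\star_j$ are bidifferential, and $\star_0$ is the product.*

*3) For compactly supported $a$ and $b$, the operator $\operatorname{Op}'(b)$ has order $0$, and $\operatorname{Op}'(b)\operatorname{Op}(a)=\operatorname{Op}((b\circ\mu)a)+O(h)$ between any two Sobolev spaces.*

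For even $s$, the usual parametrix shows that $\Lambda^s$ belongs to this calculus, with principal symbol $\langle\xi\rangle^s$. This also converts the bounds of [NV] into the uniform Sobolev bounds above.

For $Y\in\mathfrak g'$, the operators $\widehat Y$ commute modulo $h$, and they are symmetric on $\mathcal H^s$ up to $h$ times operators of order $0$. Integration by parts therefore gives, for $G'$-smooth $u\in\mathcal H^s$ and small $h$,
$$\|\widehat Y_1\cdots\widehat Y_ju\|_s\le C(\|\Delta'^ku\|_s+\|u\|_s)\qquad(j\le2k).\tag{1.2.1}$$
If $\pi$ is irreducible, Harish-Chandra's bound on $K$-multiplicities gives, for large $N$,
$$\operatorname{tr}\Lambda^{-2N}=O(h^{-2N}).\tag{1.2.2}$$

**1.3.** Let $h$ run through a sequence tending to $0$. A *semiclassical family* consists of irreducible unitary representations $\pi=\pi_h$ whose infinitesimal characters converge after multiplication by $h$, and for which
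$$h^d\operatorname{tr}\operatorname{Op}(a)\longrightarrow\int a\,d\omega\qquad(a\in C_c^\infty(\mathfrak g))\tag{1.3.1}$$
for some $d$ and some Radon measure $\omega$.

By Fact 1.2 and (1.2.2), $\|\operatorname{Op}(a)\|_{HS}^2=O(h^{-d})$. If $a_1=1$ near $\operatorname{supp}a$, then $\operatorname{Op}(a)-\operatorname{Op}(a_1)\operatorname{Op}(a)$ is negligible. Hence the trace norm satisfies
$$\|\operatorname{Op}(a)\|_{\mathrm{tr}}=O(h^{-d}).\tag{1.3.2}$$

Let $\overline{\mathfrak g}$ be the radial compactification of $\mathfrak g$. Let $\overline W$ be the set of common zeros of those $a\in C^\infty(\overline{\mathfrak g})$ for which $\|\operatorname{Op}(a)\|\to0$. Put $W=\overline W\cap\mathfrak g$, and let $W_\infty$ be the cone over the part at infinity.

The set $W$ is closed and $G$-invariant, and it contains $\operatorname{supp}\omega$ by (1.3.2). The $G$-invariant polynomials are constant on $W$, so it is a finite union of orbits. Likewise, $W_\infty$ consists of nilpotent elements. For a family, our standing hypothesis reads
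$$\text{if }\xi\in W_\infty\text{ and }\chi(\mu\xi)=0,\text{ then }0\in\overline{G'\xi}.\tag{F}$$

*Examples.* 1) A constant family satisfies (1.3.1), with $\omega$ the wave front cycle [BV]. Its support is $\operatorname{WF}(\pi)$ [R2]. By [Ho], $\overline W$ is the closure of $\operatorname{WF}(\pi)$, so (F) is the condition of the Introduction. For linear $G$, the $m_i$ are the multiplicities in the associated cycle [SV].

2) Let $G$ be linear and $\pi_h$ tempered, and suppose the rescaled orbits tend to a regular semisimple orbit $\mathcal O$. Then $W=\mathcal O$ and $\omega=\beta_{\mathcal O}$, by Rossmann's character formula [R1].

**1.4.** We use a variant of semiclassical defect measures (cf. [Zw, Ch. 5]) that records the $\mathfrak g'$-variable separately. We pass to subsequences freely.

A sequence of $G'$-smooth unit vectors $v_h$ is *tame* if $\limsup\|\Delta'^kv_h\|\le C^k$ for all $k$. Consider the limits of
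$$\langle\operatorname{Op}(a)\operatorname{Op}'(p)v_h,v_h\rangle,\qquad a\in C^\infty(\overline{\mathfrak g}),\quad p\in\mathbb C[\mathfrak g'].$$
By Fact 1.2 and (1.2.1), they define a positive functional on a commutative algebra. By tameness, it is given by a compactly supported probability measure on $\mathfrak g'\times\overline{\mathfrak g}$. We call this the *limit measure*.

Let $\Gamma$ be the set of points whose Dirac mass is a limit measure. It is $G'$-invariant, and it is closed by a diagonal argument. It contains the support of every limit measure: apply to $v_h$ high powers of a symbol that peaks at the given point.

The finite part of $\Gamma$ is $\{(\mu\xi,\xi):\xi\in W\}$. Indeed, it is contained in this graph by Fact 1.2. Conversely, let $\xi\in W$, and let $a$ be supported near $\xi$ with $a(\xi)\neq0$. Suitable normalized vectors $\operatorname{Op}(a)v_h$ then have a limit measure supported near $(\mu\xi,\xi)$.

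## §2. Generic geometry of the moment map

**2.1.** The set $\Sigma=\chi(\mu W)$ is semialgebraic. Take $y_0=\chi(\lambda_0)\in\Sigma$ with $\lambda_0\in\mathfrak g'$ semisimple. Let $\mathfrak l$ be the centralizer of $\lambda_0$ and $\mathfrak z$ its centre. Let $\mathfrak t$ be the complexification of a Cartan subalgebra of $\mathfrak l$, and $\widetilde\Sigma\subset\mathfrak t$ the preimage of $\Sigma$.

The projection $\mathfrak t\to\mathfrak z_{\mathbb C}$ is invariant under the stabilizer of $\lambda_0$ in the Weyl group. So near $\lambda_0$ it equals $\zeta\circ\chi$, where $\zeta$ is holomorphic near $y_0$ and maps real points to $\mathfrak z$.

For $Z\in\mathfrak z$ and $\chi(\lambda)$ near $y_0$, let $Z(\lambda)\in\mathfrak g'$ be the gradient of $\langle\zeta\circ\chi,Z\rangle$ at $\lambda$. If $g\in G'_{\mathbb C}$ moves $\lambda_s$ into $\mathfrak t$ near $\lambda_0$, then $Z(\lambda)=g^{-1}Z$. Indeed, our invariant function equals $\langle\cdot,Z\rangle$ on $\mathfrak l_{\mathbb C}$ near $g\lambda$, and $\mathfrak l_{\mathbb C}^\perp\subset[\mathfrak g'_{\mathbb C},g\lambda]$.

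For $\xi\in W$ over $y_0$, put
$$\mathfrak z_\xi=\{Z\in\mathfrak z:[Z(\mu\xi),\xi]=0\},\qquad\mathfrak c_\xi=\mathfrak z\cap\mathfrak z_\xi^\perp,\qquad E_\xi=\lambda_0+(\mathfrak c_\xi)_{\mathbb C}.$$

Identify all complex Cartan subalgebras by conjugation. Then *only finitely many affine spaces $E_\xi$ occur as $y_0$ and $\xi$ vary.* To see this, note that $\mathfrak z_{\mathbb C}$ and $(\mathfrak z_\xi)_{\mathbb C}$ are intersections of kernels of weights of $\mathfrak t$ on $\mathfrak g_{\mathbb C}$. Moreover, $\langle\lambda_0,Z\rangle=\langle\xi_s,Z(\mu\xi)\rangle$ for $Z\in\mathfrak z_\xi$. The centralizer of $\mathfrak z_\xi$ in $G_{\mathbb C}$ moves $g\xi_s$ into a fixed Cartan subalgebra containing $\mathfrak t$, where it lies in one fixed Weyl orbit.

We call $y_0$ *generic* if the following two conditions hold.

- Near $\lambda_0$, the set $\widetilde\Sigma$ is a manifold on which the centralizer is constant.
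- The point $\lambda_0$ lies in none of the above affine spaces of complex dimension less than $\dim_{\lambda_0}\widetilde\Sigma$.

Since $\chi|_{\mathfrak t}$ is finite, $\dim_{\mathbb R}(E\cap\widetilde\Sigma)\le\dim_{\mathbb C}E$ for each of these spaces $E$. Hence the generic points are open and dense in $\Sigma$.

**Lemma 2.1.** *Let $y_0$ be generic. There is a subspace $\mathfrak c\subset\mathfrak z$ such that $\widetilde\Sigma=\lambda_0+\mathfrak c$ near $\lambda_0$, and $\mathfrak c_\xi=\mathfrak c$ for every $\xi\in W$ with $\chi(\mu\xi)$ near $y_0$.*

*Proof.* Near $\lambda_0$ we have $\widetilde\Sigma=\zeta(\Sigma)\subset\mathfrak z$. The differential of $\zeta\chi\mu:G\xi\to\mathfrak z$ at $\xi$ has image $\mathfrak c_\xi$. So $\mathfrak c_\xi$ lies in the tangent space of $\widetilde\Sigma$, and the second condition gives equality. These tangent spaces take finitely many values, and so they are locally constant. ∎

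**2.2.** From now on, fix a generic $y_0$ and a small neighbourhood $U_*\subset\mathbb R^n$ of it. Since $\mathfrak z_\xi$ is algebraic, $\mathfrak c$ is the sum of its hyperbolic and elliptic parts:
$$\mathfrak c=\mathfrak a\oplus\mathfrak b,\qquad r=\dim\mathfrak a .$$
Let $\nu:U_*\to\mathfrak a$ be the $\mathfrak a$-component of $\zeta$. It is a submersion, and we put $s(\tau)=\nu(\chi(h\lambda_\tau))/h$. The formula
$$\Phi_Y\xi=e^{\operatorname{ad}Y(\mu\xi)}\xi\qquad(Y\in\mathfrak c)$$
defines commuting Hamiltonian flows on $(\chi\mu)^{-1}U_*$. They preserve $\mu$, $W$ and $\omega$.

**Lemma 2.2.** *Let $\xi\in W$ lie over $U_*$, and let $0\ne Y\in\mathfrak a$. Then $\xi$ has a non-zero component with negative eigenvalue under $\operatorname{ad}Y(\mu\xi)$.*

*Proof.* Otherwise $\xi_0=\lim_{t\to\infty}\Phi_{-tY}\xi$ exists in $W$, and $\mu\xi_0=\mu\xi$. Then $Y\in\mathfrak z_{\xi_0}\subset\mathfrak c^\perp$, which contradicts $\langle Y,Y\rangle>0$. ∎

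Thus $0$ is an interior point of the convex hull of the $\mathfrak a$-weights of $\xi$. This condition defines an invariant open set $\mathcal U\subset(\chi\mu)^{-1}U_*$ on which $\mathfrak a$ acts properly. For $a\in C_c^\infty(\mathcal U)$, put $a^\flat=\int_{\mathfrak a}a\circ\Phi_t\,dt$. The quotient measure is defined by
$$\int_{W/\mathfrak a}a^\flat\,d\omega=\int a\,d\omega .$$

## §3. The microsupport at infinity

**3.1.** By (F) and compactness, there are $g_1,\dots,g_k\in G'$ with the following property: each $\xi\in W_\infty$ with $\chi(\mu\xi)=0$ satisfies $|g_j\xi|\le|\xi|/2$ for some $j$. Fix an even integer $N$ that satisfies $4^N>k$ and (1.2.2).

**Fact 3.1** (Gelfand–Kostyuchenko; see [Be]). *A Hilbert–Schmidt $G'$-map from $\mathcal H^N$ to a direct integral $\int\mathcal H_\sigma\,d\sigma$ of unitary representations is given almost everywhere by Hilbert–Schmidt $G'$-maps $\iota_\sigma^*:\mathcal H^N\to\mathcal H_\sigma$. If it has dense image, then the adjoints $\iota_\sigma:\mathcal H_\sigma\to\mathcal H^{-N}$ are injective almost everywhere.*

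Apply this to $\mathcal H=\int\tau\otimes\mathcal M_\tau$. Each vector of $\mathcal M_\tau$ gives a Hilbert–Schmidt $G'$-map $u:\tau\to\mathcal H^{-N}$.

**Lemma 3.1.** *Fix $R_0$. For small $h$, the following hold for almost all $\tau$ with $|Q(\tau)|\le R_0$.*

*1) The multiplicity space $\mathcal M_\tau$ is finite dimensional, and $\tau$ has a $K'$-type with $\Delta_{K'}\le R$, where $R$ depends only on $R_0$.*

*2) For a real $G'$-invariant polynomial $f$ on $\mathfrak g$, the operator $\operatorname{Op}(f)$ acts on $\mathcal M_\tau$ with uniformly bounded norm.*

*Moreover:*

*3) Every limit, as $h\to0$, of points of the spectrum of $Q$ lies in $\Sigma$.*

*Proof.* Take maps $u_h:\tau_h\to\mathcal H^{-N}$ of Hilbert–Schmidt norm $1$, with $Q(\tau_h)\to y$. The functionals $a\mapsto\operatorname{tr}\big(u_h^*\operatorname{Op}(a\langle\xi\rangle^{-2N})u_h\big)$ converge to a probability measure $\rho$ on $\overline W$. We claim that $\rho$ is carried by $W\cap(\chi\mu)^{-1}(y)$.

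Since $(Q-Q(\tau_h))u_h=0$, we have $\chi\mu=y$ on the finite part of $\operatorname{supp}\rho$, and $\chi\mu=0$ on its directions at infinity. Equivariance gives, for continuous $a$ and $g\in G'$,
$$\int a(g\xi)\,\big(\langle\xi\rangle/\langle g\xi\rangle\big)^{2N}d\rho=\int a\,d\rho .$$
The same then holds for the indicator function of the boundary $\partial\overline{\mathfrak g}$. Summing over $g_1,\dots,g_k$ gives $4^N\rho(\partial\overline{\mathfrak g})\le k\rho(\partial\overline{\mathfrak g})$. This proves the claim, and with it 3).

It follows that, for some $R$ and all small $h$, the map $u\mapsto1_{\Lambda^2\le R}\,u$ is injective. Otherwise we would obtain a measure $\rho$ carried by the boundary. This map takes values in the $K'$-maps from $\tau$ to a finite dimensional space on which $\Delta_{K'}\le R$. This gives 1).

The closure of $\operatorname{Op}(f)$ is symmetric and commutes with $G'$. By 1), it acts on $\mathcal M_\tau$ by a Hermitian matrix. Suppose that $\operatorname{Op}(f)u_h=c_hu_h$ with $|c_h|\to\infty$. Then $\operatorname{Op}(a)u_h=c_h^{-1}\operatorname{Op}(a)\operatorname{Op}(f)u_h\to0$ for all $a\in C_c^\infty(\mathfrak g)$. This contradicts the claim, and 2) follows. ∎

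In particular, $\chi(\lambda)\in\Sigma$ at every point $(\lambda,\cdot)$ of $\Gamma$.

**3.2.** For $\xi\neq0$, write $[\xi]$ for the point at infinity in the direction of $\xi$. Define $\eta_\xi\in\mathfrak g'\cap\mathfrak p$ by
$$\langle\eta_\xi,Y\rangle=([Y,\xi],\xi)/|\xi|^2\qquad(Y\in\mathfrak g').$$

**Lemma 3.2.** *Let $(\lambda,[\xi])\in\Gamma$.*

*1) Every $G'$-invariant polynomial $f$ on $\mathfrak g'\times\mathfrak g$ that is homogeneous of degree $k>0$ in the second variable vanishes at $(\lambda,\xi)$.*

*2) $\chi(\lambda+s\eta_\xi)\in\Sigma$ for all $s\in\mathbb R$.*

*Proof.* Let $|\xi|=1$, and let $v_h$ have the corresponding Dirac mass as limit measure. By approximation we may take $v_h$ smooth for $G$. Note that $\Lambda^{-c}v_h\to0$ for every $c>0$.

1) We may assume $f$ is real. Put $\tilde f(\xi)=f(\mu\xi,\xi)$ and $v_h'=\operatorname{Op}(\langle\xi\rangle^{-k})v_h$, so that $v_h'\to0$. In $\operatorname{Op}(\tilde f)v'_h$, move the factors that come from the first variable to the right. This shows that
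$$\operatorname{Op}(\tilde f)v_h'=f(\lambda,\xi)v_h+o(1).$$
Apply $1_{|Q|\le R_0}$ with $R_0>|\chi(\lambda)|$. The left side tends to $0$ by Lemma 3.1 (2), while $v_h$ changes by $o(1)$. Hence $f(\lambda,\xi)=0$.

2) Put $\Delta=\Lambda^2$ and $V_s=\Lambda^{is/h}$. We use the formula
$$[A,\log\Delta]=\int_0^\infty(\Delta+t)^{-1}[A,\Delta](\Delta+t)^{-1}dt .$$
Let $A_Y=\frac12[d\pi(Y),\Delta]\Delta^{-1}$. It has order $0$, and its symbol at $[\xi]$ is $-\langle\eta_\xi,Y\rangle$.

The commutator $[[d\pi(Y),\Delta],\Delta]$ is $h$ times an operator of order $3$. Commuting one resolvent in the formula therefore gives
$$\tfrac12[d\pi(Y),\log\Delta]=A_Y+O(h),$$
the integrand of the error being $O(h(1+t)^{-3/2})$. Similarly, $[A_Y,\Delta]$ is $h$ times an operator of order $1$, so $[A_Y,\log\Delta]\Lambda^{1/2}=O(h)$.

Differentiate in $s$. The second estimate gives $V_s^*A_YV_sv_h=A_Yv_h+o(1)$. The first then gives
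$$\widehat YV_sv_h=\langle\lambda-s\eta_\xi,Y\rangle V_sv_h+o(1).$$
Choose $b\in C_c^\infty(\mathfrak g')$ with $b(\lambda-s\eta_\xi)=1$. Then $\operatorname{Op}'(b)V_sv_h=V_sv_h+o(1)$ is an approximate eigenvector of $Q$ with eigenvalue $\chi(\lambda-s\eta_\xi)$. Now apply Lemma 3.1 (3). ∎

**3.3.** Condition (F) concerns the group $G'$. We now transfer it to the abelian flow.

**Proposition 3.3.** *If $(\lambda,[\xi])\in\Gamma$ and $\chi(\lambda)\in U_*$, then $e^{t\operatorname{ad}Y(\lambda)}\xi\to0$ as $t\to\infty$ for some $Y\in\mathfrak a$.*

*Proof.* By Lemma 3.2 (1), the points $(\lambda,\xi)$ and $(\lambda_s,0)$ have the same invariants. We use the real Hilbert–Mumford theorem [Bi]: from any real point, some hyperbolic one-parameter subgroup leads to a point whose complex orbit is closed. It gives a hyperbolic $Z\in\mathfrak g'$ that contracts $\xi$ to $0$ and $\lambda$ to a semisimple element.

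Now $\lambda$ lies in the parabolic subalgebra defined by $Z$. After conjugating $Z$ by the unipotent radical, we may assume $[Z,\lambda_s]=0$. Then $Z$ contracts $\lambda_n$ to $0$. After conjugating everything by $G'$, we may assume that $Z$ and $\lambda_s$ lie in a self-adjoint Cartan subalgebra. Write $\mathfrak l$ for the centralizer of $\lambda_s$, and regard $\mathfrak c$ as a subspace of its centre by $Y\mapsto Y(\lambda)$. Decompose
$$Z=Y+Y_0,\qquad Y\in\mathfrak a,\qquad Y_0\in\mathfrak l\cap\mathfrak p\cap\mathfrak c^\perp .$$

Split $\xi$ into joint eigenvectors of $(Y,Y_0)$. Let $(\alpha,\alpha_0)$ be the lexicographically largest pair of eigenvalues, and $\xi'$ the corresponding component. Then $\alpha+\alpha_0<0$. Flowing by $Y+\varepsilon Y_0$ with $\varepsilon>0$ small shows that $(\lambda_s,[\xi'])\in\Gamma$.

Let $\eta$ be the projection of $\eta_{\xi'}$ to $\mathfrak l$. By the implicit function theorem, $\lambda_s+s\eta_{\xi'}$ is conjugate to an element $\lambda_s+s\eta+O(s^2)$ of $\mathfrak l$. By Lemmas 3.2 (2) and 2.1, this element is the sum of a point of $\lambda_s+\mathfrak c$ and a nilpotent element of $[\mathfrak l,\mathfrak l]$. Letting $s\to0$, we see that $\eta$ lies in $\mathfrak c$ up to such a nilpotent element. But $\eta\in\mathfrak p$ is semisimple, so $\eta\in\mathfrak c$.

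Hence $\alpha_0=\langle\eta,Y_0\rangle=0$, and $\alpha<0$. Since $\alpha$ is the largest eigenvalue of $Y$ occurring in $\xi$, the element $Y$ contracts $\xi$. ∎

**3.4. Corollary.** *For $b\in C_c^\infty(\chi^{-1}U_*)$, the quotient $(W\cap\mu^{-1}\operatorname{supp}b)/\mathfrak a$ is compact. There is $a\in C_c^\infty(\mathcal U)$, supported over $\operatorname{supp}b$, with $a^\flat=b\circ\mu$ on $W$.*

*Proof.* If the quotient is not compact, then points of minimal norm in their $\mathfrak a$-orbits tend to some $(\lambda,[\xi])\in\Gamma$. By Proposition 3.3, a fixed $\Phi_Y$ eventually shortens these points, which is absurd. The second assertion follows by a partition of unity. ∎

**3.5.** Fix open sets $U\Subset U_1\Subset U_2\Subset U_*$. Fix a large $R$, and put $e=1_{\Delta_{K'}\le R}$. This projection commutes with $\Lambda$ and $Q$.

Choose a linear map $\ell:\mathbb R^n\to\mathbb R^{n-r}$ such that $(\nu,\ell)$ are coordinates on $U_*$. Since $U_*$ is small, we can extend $\nu$ so that $(\nu,\ell)$ is a diffeomorphism of $\mathbb R^n$, affine outside a compact set. For $y\in\overline{U_2}$ and $h\le w\le h^{2/3}$, introduce the functions
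$$x=(x',x'')=\Big(\frac{d\nu_y(q-y)}h,\ \frac{\ell(q-y)}w\Big),\qquad\vartheta=\frac{\nu(q)-\nu(y)}h$$
of $q\in\mathbb R^n$. We use the same letters for their values at $Q$. Then
$$\vartheta=x'+O(h^{1/3}|x|^2),\tag{3.5.1}$$
and all $x$-derivatives of $\vartheta-x'$ are $O(h^{1/3})$ on bounded sets.

Let $y=y_h$ converge to $y_\infty$. A *quasimode* is a sequence of $G'$-smooth unit vectors $u_h\in e\mathcal H^{-N}$ such that, in $\mathcal H^{-N}$,
$$x^\alpha u_h=O(1)\ \text{ for every }\alpha,\qquad(x'-c_h)u_h\to0\ \text{ for some bounded }c_h\in\mathfrak a .$$
By (1.1.1) and (1.2.1), the vectors $\Lambda^{-N}u_h$ are tame. Their limit measure $\rho$ is supported where $\chi(\lambda)=y_\infty$.

**Proposition 3.5.** *The limit measure of a quasimode has no mass at infinity. Thus it is a measure on $W\cap(\chi\mu)^{-1}(y_\infty)$.*

*Proof.* Let $Y\in\mathfrak a$ and $A=\operatorname{Op}(a\langle\xi\rangle^{-2N})\operatorname{Op}'(p)$. The expectation of $[\langle Y,x'\rangle,A]$ in $u_h$ tends to $0$. By equivariance, this says that
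$$\int\langle\xi\rangle^{2N}\,\mathcal V\big(pa\langle\xi\rangle^{-2N}\big)\,d\rho=0,\qquad\mathcal V=[Y(\lambda),\xi]\cdot\partial_\xi .$$
By density, $pa$ may be replaced by any smooth function. Integrating along the flow gives
$$\int\big(\langle\xi\rangle/\langle e^{t\operatorname{ad}Y(\lambda)}\xi\rangle\big)^{2N}d\rho=1\qquad\text{for all }t .$$
By Fatou's lemma, the points at infinity contracted by $Y$ form a null set. Being contracted is an open condition on $Y$. So by Proposition 3.3, countably many such sets cover the part of $\operatorname{supp}\rho$ at infinity. ∎

Suppose that every sequence chosen from some class of vectors is a quasimode. A diagonal argument then shows that their limit measures are uniformly tight in $W$.

## §4. Decay along the continuous spectrum

**4.1.** This section is needed only when $r>0$. Its aim is an estimate that holds for all times, uniformly in $h$.

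**Proposition 4.1.** *Fix $k$ and a compact subset of $\mathbb R^n$. For small $h$ and smooth $\phi$ supported in this set,*
$$\|e^{i\langle t,\vartheta\rangle}\phi(x)\,e\|_{\mathcal H^N\to\mathcal H^{-N}}\le C(1+|t|)^{-k}\qquad(t\in\mathfrak a).$$
*The constant is independent of $h$, $y$ and $w$, and is controlled by finitely many derivatives of $\phi$.*

We first treat linear phases $t\cdot x$ with $t\in\mathbb R^n$. Fix a unit vector $Y\in\mathfrak a$. Let $|t|\ge1$, and let $\hat t=t/|t|$ lie within a small distance $\delta$ of $(Y,0)$. Let $x^0=x(q^0)$ range over a bounded set.

**4.2.** Take bases $X_j$, $X^j$ of $\mathfrak g$ that are dual for the trace form. Put
$$\mathbf Xv=\sum X^j\otimes\widehat X_jv .$$
This is a $G'$-map $\mathcal H^1\to\mathfrak g_{\mathbb C}\otimes\mathcal H$, with symbol $\xi$. Let $\widetilde Q$ be the action of $Q$ on the tensor product, so that $\mathbf XQ=\widetilde Q\mathbf X$. The operators $\widetilde Q$ commute with $Q=1\otimes Q$. Below, $\gamma$ runs through the weights of $\mathfrak t$ on $\mathfrak g_{\mathbb C}$.

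**Fact 4.2** (Kostant [Kos]; see [BG, §2]). *A polynomial in $(Q,\widetilde Q)$ acts as zero if it vanishes at $(\chi(\lambda),\chi(\lambda-ih\gamma))$ for all $\lambda\in\mathfrak t$ and all $\gamma$.*

Put $D=\hat t\cdot(x(\widetilde Q)-x(Q))$. Define a polynomial $P(q,z)$ by
$$P(\chi(\lambda),z)=\prod_\gamma\Big(z-\hat t\cdot\big(x(\chi(\lambda))-x(\chi(\lambda+ih\gamma))\big)\Big).$$
Then $P(\widetilde Q,D)=0$.

Near $\lambda_0$, the map $\nu\circ\chi$ is the projection to $\mathfrak a_{\mathbb C}$. Hence, for complex $q$ near $y$, the roots of $P(q,\cdot)$ are
$$-i\gamma(Y)+O(\delta+|q-y|+h).$$
On a polydisc of small fixed radius about $y$, we may therefore factor $P=P_-P_+$. The factor $P_-$ contains the roots with $\gamma(Y)<0$, and
$$P_+(q,z)=\sum_jc_j(q)z^j$$
contains the others. The $c_j$ are holomorphic and uniformly bounded. Fix $N'$ such that the operators $D^j\mathbf X$, for $j\le\deg P$, are uniformly bounded from $\mathcal H^{-N}$ to $\mathfrak g_{\mathbb C}\otimes\mathcal H^{-N'}$.

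**4.3. Lemma.** *There are $C$ and $k_0$ such that, for small $\delta$ and $h$ and all $G'$-smooth $u\in e\mathcal H^{-N}$,*
$$\|u\|_{-N}\le C\|P_+(q^0,D)\mathbf Xu\|_{-N'}+C\sum_{1\le|\alpha|\le k_0}\|(x-x^0)^\alpha u\|_{-N}.$$

*Proof.* Otherwise, letting $\delta,h\to0$ and $C,k_0\to\infty$, we obtain a quasimode with $P_+(q^0,D)\mathbf Xu_h\to0$. Over $y_\infty$, the symbol of $D$ tends to $-i\operatorname{ad}Y(\mu\xi)$. By Proposition 3.5, there is then a point $\xi\in W$ over $y_\infty$ with
$$\prod_{\gamma(Y)\ge0}\big(\operatorname{ad}Y(\mu\xi)-\gamma(Y)\big)\,\xi=0 .$$
This contradicts Lemma 2.2. ∎

**4.4.** We localize by a damped exponential, as in the FBI transform. Fix an integer $M\ge3$ that bounds the degrees of the components of $\chi$. Put
$$\kappa(q)=\varepsilon_0\sum_j(x_j-x_j^0)^2+h^{-3}\,\Omega(q-q^0)^{2M},\qquad F=e^{it\cdot x-|t|\kappa}.$$
Let $\tilde c_j$ be the Taylor polynomial of $c_j$ at $q^0$ of degree $\lceil|t|\rceil$. We call the polynomials $x_j-x_j^0$ and $\tilde c_j-c_j(q^0)$ *small factors*.

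**Lemma 4.4.** *Let $\varepsilon_0$ be small. There is $c>0$ such that, for each $l$, for small $h$, and for every product $p$ of $l$ small factors,*
$$\Big\|\sum_jD^j\mathbf X\,(\tilde c_jpF)(Q)v\Big\|\le C_l\,e^{-c|t|}\|v\|_1\quad(v\in e\mathcal H^1),\qquad\|(pF)(Q)e\|\le C_l|t|^{-l/2}.$$

*Proof.* By (1.1.1), on each $K'$-isotypic component the operator $|t|\kappa(Q)-it\cdot x$ agrees with a strongly elliptic element of $U(\mathfrak g'_{\mathbb C})$. By Langlands' theorem [Ro, Chs. I and III], such an element generates a semigroup in every continuous Banach representation, given by convolution with a universal kernel. Hence $\mathbf XF(Q)v=F(\widetilde Q)\mathbf Xv$.

It therefore suffices to bound the operator
$$\sum_jD^j(\tilde c_jpF)(\widetilde Q)\tag{4.4.1}$$
uniformly in $\tau\in\widehat{G'}$, on the part of $\mathfrak g_{\mathbb C}\otimes\tau$ where $\Delta_{K'}\le R$. Put $q=Q(\tau)$ and $\varrho=1+|\Omega(q)|$. On this space, a word of length $j$ in the $\widehat Y$ has norm $O(\varrho^{j/2})$. Thus
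$$|q|+\|x(\widetilde Q)-x(q)\|\le C\varrho^{M/2},\qquad\|\Omega(\widetilde Q-q^0)-\Omega(q-q^0)\|\le Ch\varrho^{1/2}.$$
Young's inequality now gives
$$\|e^{-|t|\kappa(\widetilde Q)}\|\le\exp\big(-\tfrac12|t|\kappa(q)+C(\varepsilon_0+h)|t|\varrho^M\big).\tag{4.4.2}$$
We distinguish two cases, using a small constant $\delta_1$.

Case 1) $|q-q^0|<\delta_1$. Here $\varrho$ and $D$ are bounded, and $\widetilde Q=q+O(h)$. By Fact 4.2, $\prod_\gamma(D-d_\gamma)=0$ for scalars $d_\gamma$ close to $-i\gamma(Y)$. So the resolvent of $D$ is uniformly bounded on fixed contours around the two groups of roots. Let $\Pi_\pm$ be the corresponding Riesz projections. Then, for some $c>0$,
$$\|e^{i|t|D}\Pi_-\|\le Ce^{-2c|t|}.$$
On the range of $\Pi_+$, the operator $P_-(\widetilde Q,D)$ is invertible. Hence $P_+(\widetilde Q,D)\Pi_+=0$, and
$$\Big\|\sum_jD^j\tilde c_j(\widetilde Q)\,\Pi_+\Big\|\le C(C\delta_1)^{|t|}.$$
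For small $\delta_1$, this outweighs the bound $\|e^{i|t|D}\|\le e^{C|t|}$. Now $e^{it\cdot x(\widetilde Q)}=e^{it\cdot x(q)}e^{i|t|D}$, and $\|p(\widetilde Q)\|\le C(1+|x(q)-x^0|)^l$. So (4.4.2) bounds (4.4.1) by $Ce^{-c|t|}$, once $\varepsilon_0$ and $h$ are small.

Case 2) $|q-q^0|\ge\delta_1$. Here $\kappa(q)\ge c'h^{-1}\varrho^{2M}$ for some $c'>0$. For bounded $\varrho$ this comes from the first term of $\kappa$, and for large $\varrho$ from the second. The factors of (4.4.1) other than $e^{-|t|\kappa(\widetilde Q)}$ have total norm at most $h^{-l}\exp(C_l|t|\varrho^M)$. So for small $h$, the norm of (4.4.1) is at most $e^{-|t|}$.

The second estimate follows from the spectral theorem. In Case 1, each small factor is $O(|x-x^0|)$. In Case 2, $|pF|\le e^{-|t|}$ as above. ∎

**4.5.** *Proof of Proposition 4.1.* Put $\mathsf n(p)=\|(pF)(Q)v\|_{-N}$. Apply Lemma 4.3 to $u=(pF)(Q)v$, and write $c_j(q^0)=\tilde c_j-(\tilde c_j-c_j(q^0))$. The first estimate of Lemma 4.4 gives
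$$\mathsf n(p)\le Ce^{-c|t|}\|v\|_1+C\sum_{p'}\mathsf n(pp'),$$
where $p'$ runs through the products of between $1$ and $k_0$ small factors. Iterate $2k$ times and use the second estimate. For every $k$ and small $h$, we obtain
$$\|F(Q)v\|_{-N}\le C_k|t|^{-k}\|v\|_1.\tag{4.5.1}$$

Next we remove the damping. The function $e^{-|t|\kappa}$ depends only on $x-x^0$. Its integral is at least $c|t|^{-n/2}$, because $h^{-3}w^{2M}\to0$. Let $g_t$ be the corresponding probability density. It has Gaussian tails at scale $|t|^{-1/2}$. So, in the supremum norm,
$$\phi=g_t*\phi_t+O(|t|^{-J/2}),\qquad\phi_t=\sum_{j<J}(1-g_t*)^j\phi .$$
The functions $\phi_t$ are bounded in $L^1$, and have mass $O(|t|^{-\infty})$ outside a fixed compact set. Integrate (4.5.1) against $\phi_t(x^0)$. This proves the required estimate for $e^{it\cdot x}\phi(x)e$. By compactness in $Y$, it holds for $t$ in a fixed conic neighbourhood of $\mathfrak a\times\{0\}$.

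Finally, choose $\phi_1\in C_c^\infty(\mathbb R^n)$ equal to $1$ on $\operatorname{supp}\phi$. For $t\in\mathfrak a$, Fourier inversion gives
$$e^{i\langle t,\vartheta\rangle}\phi(x)=\int f_t(t_1)\,e^{it_1\cdot x}\phi_1(x)\,dt_1$$
with $f_t$ uniformly bounded. By (3.5.1) and non-stationary phase, $f_t(t_1)=O((|t|+|t_1|)^{-\infty})$ unless $|t_1-(t,0)|$ is at most a small fixed multiple of $|t|$. The estimate for linear phases completes the proof. ∎

## §5. Asymptotic branching formula (general case)

**5.1. Theorem.** *Assertions 1) and 2) of Theorem A hold for every semiclassical family satisfying (F), and every $U\Subset U_*$.*

We prove this in §5.5, after three preparatory steps.

**5.2.** By Proposition 4.1, the spectrum of $\nu(Q)/h$ on $1_{U_2}(Q)e\mathcal H$ is absolutely continuous. By Lemma 3.1 (1), this space generates $1_{U_2}(Q)\mathcal H$ under $G'$. Hence
$$1_{U_2}(Q)\mathcal H=\int^\oplus_{\mathfrak a}\mathcal H_s\,\frac{ds}{(2\pi)^r},$$
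where $\nu(Q)=hs$ on $\mathcal H_s$. Let $\iota_s:\mathcal H_s\to\mathcal H^{-N}$ be the maps of Fact 3.1. Fourier inversion gives, for almost all $s$ and all $\phi\in C_c^\infty(U_2)$,
$$\iota_s\,\phi(Q)e\,\iota_s^*=\int_{\mathfrak a}e^{i\langle t,\,\nu(Q)/h-s\rangle}\phi(Q)e\,dt.\tag{5.2.1}$$
From now on we discard the exceptional values of $s$.

**5.3.** Take $w=h^{2/3}$, $y\in U_1$ and $s=\nu(y)/h$. Let $\mathcal E(y)\subset e\mathcal H_s$ be the spectral subspace on which $x''$ lies in the cube $I=[-1,1]^{n-r}$. In §5.3 and §5.4 we identify it with its image under $\iota_s$, and *give it the norm of $\mathcal H^{-N}$*.

**Lemma 5.3.** *We have $\dim\mathcal E(y)=O(h^{-2N})$. On $\mathcal E(y)$, uniformly in $y$,*
$$\|x'\|=o(1),\qquad\|p(x'')\|\le\sup_I|p|+o(1)\quad\text{for each polynomial }p .$$
*In particular, every sequence of unit vectors in these spaces is a quasimode.*

*Proof.* Let $\mathcal E\subset e\mathcal H^{-N}$ be spanned by $G'$-smooth eigenvectors of $Q$ whose eigenvalues satisfy $\vartheta=0$ and $x''\in I$. Suppose first that $\dim\mathcal E\le h^{-2N-1}$.

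Triangularize the $Q_j$ simultaneously in an orthonormal basis. We use an observation of Kahan [Ka]: if a triangular matrix $A$ has real diagonal, then
$$\|A-\operatorname{diag}A\|\le\log_2(2\dim\mathcal E)\,\|A-A^*\| .$$
Indeed, repeated bisection writes the strictly upper triangular part of $A-A^*$ as a sum of at most that many block matrices, each of norm at most $\|A-A^*\|$.

For $A=\Omega(Q)$, Fact 1.2, (1.1.1) and (1.2.1) give $\|A-A^*\|\le Ch(1+\|A\|)$. Hence $\|A\|=O(1)$. By (1.2.1), every word in the $\widehat Y$ is then bounded on $\mathcal E$. So $\|Q_j-Q_j^*\|=O(h)$, and
$$Q_j=\operatorname{diag}Q_j+O(h\log h^{-1}).$$
This gives the bound for $p(x'')$, and also $\|Q-y\|=O(w)$. Expand the identity $\nu(Q)=\nu(y)$ in a power series about $y$. This gives $\|x'\|=O(w^2/h)=o(1)$.

Thus unit vectors in such spaces $\mathcal E$ are quasimodes. By uniform tightness, a fixed projection $1_{\Lambda\le C}$ is injective on $\mathcal E$. By (1.2.2), $\dim\mathcal E=O(h^{-2N})$. So for small $h$, no such space has dimension $\lfloor h^{-2N-1}\rfloor$, and the assumption on the dimension can be dropped.

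If the spectrum of $Q$ on $\mathcal E(y)\subset\mathcal H_s$ were infinite, then Fact 3.1, applied to $\iota_s^*$, would give infinitely many independent eigenvectors of the above kind. Hence the spectrum is finite, and $\mathcal E(y)$ is itself one of the spaces $\mathcal E$. ∎

By Lemma 3.1 (1), $e$ vanishes on no subrepresentation of $\mathcal H_s$, for almost all $s$. So the part of $\mathcal H_s$ over $U_1$ is a direct sum of $O(h^{-C})$ irreducible representations. This proves assertion 1).

**5.4.** We now compare the Plancherel inner product on $\mathcal H_s$ with a quantity that is local in phase space.

**Proposition 5.4.** *Let $a$ and $b$ be as in Corollary 3.4, and let $\phi$ be smooth and supported in $I$. Uniformly in $y$,*
$$\operatorname{tr}_{\mathcal H_s}\big(\phi(x'')e\,\iota_s^*\operatorname{Op}(a)\iota_s\big)=\operatorname{tr}_{\mathcal H_s}\big(\phi(x'')e\operatorname{Op}'(b)\big)+o(\dim\mathcal E(y)).$$

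*Proof.* The left side is the trace on $\mathcal E(y)$ of the operator $\mathcal K=\iota_s\phi(x'')e\,\iota_s^*\operatorname{Op}(a)$. Let $u\in\mathcal E(y)$ be a unit vector.

*Step 1.* For bounded $t\in\mathfrak a$, we have in $\mathcal H$
$$e^{i\langle t,\vartheta\rangle}\operatorname{Op}(a)u=\operatorname{Op}(a\circ\Phi_{-t})u+o(1).\tag{5.4.1}$$
Indeed, $x^\alpha\operatorname{Op}(a)u=O(1)$ for all $\alpha$. So (3.5.1) and Lemma 5.3 give
$$\vartheta\operatorname{Op}(a)u=[x',\operatorname{Op}(a)]u+o(1).$$
Over $y$, the symbol of $i[\langle t,x'\rangle,\operatorname{Op}(a)]$ is $\frac d{d\sigma}\big|_{\sigma=0}a\circ\Phi_{-\sigma t}$. The same holds for each translate of $a$, and Duhamel's formula gives (5.4.1).

*Step 2.* Apply (5.2.1) to $\phi_0(\vartheta)\phi(x'')$, where $\phi_0$ is a cutoff equal to $1$ near $0$. Let $g$ be a Schwartz function on $\mathfrak a$ with $g(0)=1$ and compactly supported Fourier transform. By Proposition 4.1, inserting $g(t/L)$ into the integral causes an error $O(1/L)$. For large $L$, the factor $\phi_0(\vartheta)$ may then be omitted, by the spectral theorem.

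Truncate $g(t/L)$ to a compactly supported function $g_L$, with error at most $1/L$ in $L^1$. By (5.4.1), we have in $\mathcal H^{-N}$
$$\mathcal Ku=e\,\phi(x'')\operatorname{Op}(a_L)u+O(1/L)+o(1),\qquad a_L=\int g_L(t)\,a\circ\Phi_{-t}\,dt.\tag{5.4.2}$$
The symbols $a_L$ are uniformly bounded, and they converge to $b\circ\mu$ locally uniformly on $W$. Let $\varepsilon>0$. By Proposition 3.5 and uniform tightness, we can fix $L>1/\varepsilon$ such that
$$\|(\operatorname{Op}(a_L)-\operatorname{Op}'(b))u\|_{-N}\le\varepsilon+o(1)$$
for all unit vectors $u\in\mathcal E(y)$.

*Step 3.* Put $v=\operatorname{Op}(a_L)u$. Since $h/w\to0$, we have $p(x'')v=\operatorname{Op}(a_L)p(x'')u+o(1)$ in $\mathcal H$, for every polynomial $p$. By Lemma 5.3, the spectral measure of $x''$ in $v$ therefore concentrates on $I$, together with all its moments. Choose $p$ close enough to $\phi$ on $I$, in terms of $\varepsilon$ and $L$. Then
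$$\|\mathcal K-e\operatorname{Op}'(b)\,p(x'')\|\le C\varepsilon+o(1)\qquad\text{on }\mathcal E(y).$$
Both operators preserve $\mathcal E(y)$, so their traces differ by at most $(C\varepsilon+o(1))\dim\mathcal E(y)$. The trace of the second can be computed in the norm of $\mathcal H_s$, in which $x''$ is self-adjoint. There $p$ may be replaced by $\phi$, with an error of the same size. ∎

**5.5.** *Proof of Theorem 5.1 (2).* Write
$$\mathcal T(A)=\int\operatorname{tr}_{\mathcal H_s}A\ \frac{ds}{(2\pi)^r}.$$
Choose $\phi\ge0$ whose $\mathbb Z^{n-r}$-translates sum to $1$. Let $y_{s,j}$ be the point with $\nu=hs$ and $\ell=wj$. Give it the weight
$$c_{s,j}=1_{U_1}(y_{s,j})\,\min\big(1,\ \exp(C_0-\operatorname{dist}(y_{s,j},U)/w)\big).$$
For $\nu(q)=hs$, put $\psi(q)=\sum_jc_{s,j}\,\phi(\ell(q)/w-j)$. Then $0\le\psi\le1$, and $\psi=1$ on $U$ if $C_0$ is large.

Adjacent weights are comparable, except near $\partial U_1$, where they are $O(h^\infty)$. Hence
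$$\sum_jc_{s,j}\dim\mathcal E(y_{s,j})\le C\operatorname{tr}_{\mathcal H_s}(\psi(Q)e)+O(h^\infty).$$
Sum Proposition 5.4 with these weights and integrate over $s$. This gives
$$\operatorname{tr}_{\mathcal H}\big(\psi(Q)e\operatorname{Op}(a)\big)=\mathcal T\big(\psi(Q)e\operatorname{Op}'(b)\big)+o\big(\mathcal T(\psi(Q)e)\big)+O(h^\infty).\tag{5.5.1}$$

First take $b=1$ on the compact set $\{\lambda:\chi(\lambda)\in\overline{U_2},\ |\lambda_{\mathfrak k}|^2\le R\}$. Unit vectors in $1_{U_2}(Q)e\mathcal H$ are tame, and their limit measures lie over this set. So $\operatorname{Op}'(b)=1+o(1)$ on that space. By (5.5.1) and (1.3.2),
$$\mathcal T(\psi(Q)e)=O(h^{-d}).\tag{5.5.2}$$

Now let $b$ be supported over $U$, and take $R$ larger than $|\lambda_{\mathfrak k}|^2$ on its support. Choose $a_1=1$ near $\operatorname{supp}a$, with slightly larger support. Limit measures show that $\|(1-\psi(Q)e)\operatorname{Op}(a_1)\|\to0$. By (1.3.2), the left side of (5.5.1) is therefore
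$$\operatorname{tr}\operatorname{Op}(a)+o(h^{-d})=h^{-d}\int_{W/\mathfrak a}b\circ\mu\ d\omega+o(h^{-d}).$$

On the right side, use parametrices for $\Delta_{K'}-c$ with $c\ge R$, and for $|Q-q|^2$ with $q\notin U$. These operators are elliptic on $\operatorname{supp}b$. So in each $\tau$, the trace norm of $(1-e)\operatorname{Op}'(b)$ is $O(h^\infty)$. The same holds for $\operatorname{Op}'(b)$ itself if $Q(\tau)\notin U$. Since each $\mathcal H_s$ contributes only $O(h^{-C})$ summands, the right side of (5.5.1) equals
$$\mathcal T\big(1_U(Q)\operatorname{Op}'(b)\big)+o(h^{-d}).$$
This is the required formula. ∎

## §6. Exact multiplicities (free case)

**6.1.** In this section $G$ is linear, $\omega=\sum m_i\beta_{\mathcal O_i}$ with $\dim\mathcal O_i=2d$, and $G'$ acts freely on the part of $W$ over $U_*$. Then $\mu$ is a submersion on each orbit there. Hence $\lambda_0$ is regular, and $\mathfrak c=\mathfrak a\oplus\mathfrak b$ is a Cartan subalgebra. Let $T=\exp\mathfrak b$, and let $\mathcal L\subset\mathfrak b$ be its character lattice. Put $2d'=\dim G'-n$.

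For small $h$, every unitary $\tau$ with $Q(\tau)\in U_2$ is tempered. Indeed, the real part of its continuous Langlands parameter is bounded. Since $\tau$ is Hermitian, some Weyl group element changes the sign of this real part and fixes the rest of the parameter. Far from the walls, that element must be the identity.

**Fact 6.1** (Harish-Chandra; Rossmann [R1]; see also [NV]). *These tempered representations are attached to the admissible orbits $\mathcal O'=G'\lambda$. Admissibility means that the elliptic part of $\lambda$ lies in the $\rho$-shifted character lattice. Each admissible orbit carries $|\pi_0(G'_\lambda)|$ representations, and each of them satisfies*
$$\Theta^h_\tau(b)=h^{-d'}\big(\beta_{h\mathcal O'}(b)+O(h)\big).$$

Put $k=d-d'-n$, and define
$$v(\mathcal O')=\sum_im_i\operatorname{vol}\big((\mathcal O_i\cap\mu^{-1}\mathcal O')/G'\big).$$
By Corollary 3.4, these quotients are compact symplectic manifolds. They have dimension $2k$, and $\operatorname{vol}$ is the Liouville volume, normalized by $(2\pi)^{-k}$.

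**Theorem 6.1.** *1) As a function of $h\mathcal O'$ over $U$, the rescaled multiplicity $h^k\,\overline m(\mathcal O')$ converges weakly to $v$. That is, its averages against test functions, over the admissible orbits, converge to those of $v$.*

*2) If $k=0$, then for small $h$ and almost all $s$, we have $\overline m(\mathcal O')=v(h\mathcal O')$ for every admissible $\mathcal O'$ with continuous parameter $s$ and $\chi(h\mathcal O')\in U$.*

**6.2.** *Proof of 1).* The set $\chi^{-1}U_*$ is a finite disjoint union of sheets $\mathcal S$. Each sheet contains exactly one orbit $\mathcal O'_\sigma$ with $\zeta\chi=\sigma$, for each $\sigma\in\zeta(U_*)$. Let $b$ be supported in one sheet.

By the symplectic cross-section theorem, $\beta_{\mathcal O_i}$ is the product of the Liouville measures of the $G'$-orbits and of the cross-section. The latter is the product of $dt\,d\sigma/(2\pi)^n$, with $t\in\exp\mathfrak c$, and the Liouville measure of the reduced space. Dividing by $\mathfrak a$, we obtain
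$$\int_{W/\mathfrak a}b\circ\mu\ d\omega=\frac{|\pi_0(G'_\lambda)|\operatorname{vol}T}{(2\pi)^n}\int\beta_{\mathcal O'_\sigma}(b)\,v(\mathcal O'_\sigma)\,d\sigma .$$

Fact 6.1 gives $\dim e\tau\asymp h^{-d'}$ for large $R$. So (5.5.2) shows that
$$\int\sum_{s(\tau)=s}m(\tau)\,ds=O(h^{d'-d}).\tag{6.2.1}$$
We may therefore insert Fact 6.1 into Theorem 5.1 and discard the error term. Since $\mathcal L$ has covolume $(2\pi)^{n-r}/\operatorname{vol}T$, assertion 1) follows. ∎

**6.3.** Let $\mathcal E_\sigma\subset e\mathcal H_s$ be the eigenspace $\zeta(Q)=h\sigma$, where $s$ is the $\mathfrak a$-component of $\sigma$. Let $\mathsf m_{\mathcal S}(\sigma)$ be the total multiplicity of the representations with this eigenvalue that belong to the sheet $\mathcal S$. Put $\mathsf m=\sum_{\mathcal S}\mathsf m_{\mathcal S}$.

**Lemma 6.3.** *Uniformly for $h\sigma\in\zeta(U_1)$ and bounded $\gamma\in\mathfrak a+\mathcal L$,*
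$$\mathsf m_{\mathcal S}(\sigma+\gamma)-\mathsf m_{\mathcal S}(\sigma)=o\big(\mathsf m(\sigma)+\mathsf m(\sigma+\gamma)\big).$$

*Proof.* Passing to a subsequence, we may assume that $\gamma$ converges, and we use its limit to construct symbols. Let $b$ be real and compactly supported in $\mathcal S$, with $|\lambda_{\mathfrak k}|^2<R$ on its support.

The group $\exp\mathfrak c$ acts through $\Phi$ freely and properly near $W$. Over $\operatorname{supp}b$, the quotient of $W$ is compact. Using local trivializations and a quadratic partition of unity, choose finitely many $a_j\in C_c^\infty(\mathcal U)$, supported over $\operatorname{supp}b$, such that
$$a_j\circ\Phi_{-t}=e^{i\langle\gamma,t\rangle}a_j\quad(t\in\mathfrak b),\qquad\sum_j|f_j|^2=b^2\circ\mu\ \text{ on }W,$$
where $f_j=\int_{\mathfrak a}e^{-i\langle\gamma,t\rangle}a_j\circ\Phi_{-t}\,dt$.

Let $P_\sigma$ be the orthogonal projection of $\mathcal H_s$ onto $\mathcal E_\sigma$. Define
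$$\mathcal K_j=\iota P_{\sigma+\gamma}\iota^*\operatorname{Op}(a_j):\mathcal E_\sigma\to\mathcal E_{\sigma+\gamma},\qquad\mathcal K_j'=\iota P_\sigma\iota^*\operatorname{Op}(\bar a_j):\mathcal E_{\sigma+\gamma}\to\mathcal E_\sigma .$$

We repeat Steps 1 and 2 of §5.4 with $w=h$. Unit vectors $u\in\mathcal E_\sigma$ are exact eigenvectors, and hence quasimodes. Formula (5.4.1) holds for all bounded $t\in\mathfrak c$, with $\zeta(Q)/h-\sigma$ in place of $\vartheta$, where $\zeta$ is extended as in §3.5.

The $\mathfrak b$-components of the eigenvalues of $\zeta(Q)/h$ lie in $\frac12\mathcal L$. So a fixed small cutoff in the $\mathfrak b$-component of $\zeta(Q)/h-\sigma-\gamma$ isolates $P_{\sigma+\gamma}$ in (5.2.1). By the first property of $a_j$, this cutoff changes $\operatorname{Op}(a_j)u$ by $o(1)$. So does $e$. Thus (5.4.2) becomes
$$\mathcal K_ju=\operatorname{Op}(a_{j,L})u+O(1/L)+o(1),$$
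where the $a_{j,L}$ are uniformly bounded and tend to $f_j$ locally uniformly on $W$. The same holds for $\mathcal K'_j$, with $\bar f_j$.

By Proposition 3.5, $\sum\mathcal K_j'\mathcal K_j=e\operatorname{Op}'(b^2)+o(1)$ on $\mathcal E_\sigma$. Likewise, $\sum\mathcal K_j\mathcal K_j'=e\operatorname{Op}'(b^2)+o(1)$ on $\mathcal E_{\sigma+\gamma}$. The two sums have the same trace. Choose $b$ non-zero on every orbit of $\mathcal S$ over $\overline{U_2}$, and apply Fact 6.1. ∎

**6.4.** *Proof of 2).* We may assume that $\zeta(U)$ is a ball. The function $\mathsf m$ is supported on boundedly many cosets of $\mathfrak a+\mathcal L$. Since $k=0$, its mean on each coset is bounded, by (6.2.1). So each coset contains a non-exceptional point where $\mathsf m\le C$.

The $\mathsf m_{\mathcal S}$ are integers. By Lemma 6.3, for small $h$ they do not change under a bounded step from a point where $\mathsf m\le C$. Repeating such steps shows that they are constant on the non-exceptional points of each coset over $U$. The function $v$ is constant on each sheet, because the finite reduced spaces form a covering space. Assertion 1) now identifies the constants. ∎

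## §7. Discrete spectra in the branching laws

**7.1.** Let $\pi$ be a fixed irreducible unitary representation satisfying (F). Let $\Sigma_{\rm disc}$ be the set of limits of $\chi(h\lambda_\tau)$, where $h\to0$ and $\tau$ runs through the irreducible subrepresentations of $\pi|_{G'}$. Call a point of $\Sigma$ *elliptic* if it is the image of an elliptic element.

**Theorem 7.1.** *We have $\Sigma_{\rm disc}\subset\Sigma$. A generic point belongs to $\Sigma_{\rm disc}$ if and only if all nearby points of $\Sigma$ are elliptic. In particular, if $\Sigma\ne\{0\}$ and its elliptic points have non-empty interior in $\Sigma$, then $\pi|_{G'}$ has infinitely many inequivalent discrete summands.*

*Proof.* The inclusion is Lemma 3.1 (3). Since $\widetilde\Sigma$ is a cone, we have $\lambda_0\in\mathfrak c$. So the ellipticity condition means that $r=0$.

If $r>0$, Theorem 5.1 (1) shows that there is no discrete summand over $U$ for small $h$. If $r=0$, the whole spectrum over $U$ is discrete. Since $\operatorname{supp}\omega=W$, the limit in Theorem 5.1 (2) is positive for a suitable $b$, however small $U$ is. ∎

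**7.2.** We verify (F) in the cases listed in the Introduction. By [Bi], $0\in\overline{G'\xi}$ if and only if all homogeneous $G'$-invariants of positive degree vanish at $\xi$.

1) *(Admissible restrictions.)* Admissibility is equivalent to $W\cap\mathfrak g'^\perp=\{0\}$; see [Ki, §1]. In this case $|\xi|\le C|\mu\xi|$ on $W$. So contracting $\mu\xi$ also contracts $\xi$.

2) *(Gan–Gross–Prasad pairs and dual pairs.)* In both cases, classical invariant theory shows that the $G'$-invariants on $W_\infty$ are integral over those that come from $\mathfrak g'$. For the Gan–Gross–Prasad pairs this holds on the whole nilpotent cone, and hence for every family.

3) *(Minimal representations.)* Let $\mathfrak g_{\mathbb C}$ be simple, let $\mathfrak g'$ be the fixed algebra of an involution $\sigma$, and let $\xi$ lie in the minimal nilpotent orbit. If $\mu\xi$ is nilpotent, then $\langle\xi,\sigma\xi\rangle=2\langle\mu\xi,\mu\xi\rangle=0$. By the Bruhat decomposition, $\xi$ and $\sigma\xi$ are root vectors for a common Cartan subalgebra, and their roots are not opposite. So the pair $(\xi,\sigma\xi)$ is unstable. Its optimal cocharacters form a $\sigma$-stable torsor under a unipotent group [Ke]. One of them is therefore fixed by $\sigma$, and it contracts $\xi$.

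**7.3.** We return to $\varpi^{p,q}$ with $p,q\ge3$, and pass to identity components. Here $W$ consists of the elements $u\wedge v$, where $u$ and $v$ span an isotropic subspace. Write $u=u'+u''$ and $v=v'+v''$. The Gram matrices of $(u',v')$ and $(u'',v'')$ are negatives of each other. Let $\delta$ be their common determinant. The set $\widetilde\Sigma$ is a finite union of rays, and its non-zero points are generic.

- The rays with $\delta>0$ have $r=0$. They occur exactly when $\min(p',q'')\ge2$ or $\min(q',p'')\ge2$. These are the two discrete families of [KO, Theorem 9.1].
- The rays with $\delta<0$ have $r=1$. They occur exactly when $p'q'p''q''\ne0$. So there is Lebesgue spectrum in precisely the cases where [KO, §9.8 (5)] predicts continuous spectrum.

**7.4.** We close with the limits of these results.

1) *(Non-generic parameters.)* For fixed $\pi$ with $\Sigma\neq\{0\}$, our formulas do not determine the spectrum at bounded parameters, or near the non-generic part of $\Sigma$. For example, they do not detect the exceptional parameters $0$ and $-\frac12$ of [KO].

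2) *(Exactness for degenerate series.)* When the action is not free, we have proved only the averaged formula. We expect an exact one whenever the reduced spaces are finite. It should involve a representation of the generic stabilizer in place of the number $m_i$.

3) *(Failure of (F).)* We conjecture that Theorem A (2) remains true without (F), as an identity in $[0,\infty]$, when $\operatorname{Op}'(b)$ is replaced by $\operatorname{Op}'(b)^*\operatorname{Op}'(b)$ and $b\circ\mu$ by $|b\circ\mu|^2$.
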